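\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Teo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Mather's $\beta$-function and integrability away from the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article deals with Birkhoff billiards whose Mather $\beta$-function is differentiable on some interval of rotation numbers. This happens whenever an annulus of the phase space, however thin and wherever it lies, is foliated by invariant curves. We prove that a smooth table of positive curvature with this property is real-analytic. Hence the Birkhoff--Poritsky conjecture, in its form with an arbitrary annulus, holds for every smooth table that is not analytic. The analytic case remains open, but we show that any counterexamples are locally determined by finitely many Fourier coefficients. We also prove the sharp inequality $\beta''+\pi^2\beta\le 0$ at smooth irrational invariant curves, and deduce that a disc is determined by its $\beta$-function on any interval.
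\end{abstract}

\maketitle

\section{Introduction}

In this note we ask what a convex billiard must look like if it is integrable on a thin annulus somewhere inside its phase space. Sorrentino \cite{Sor} translated the classical rigidity problems for billiards into questions about Mather's $\beta$-function near the rotation number $0$. We consider the same questions on an arbitrary interval of rotation numbers.

By a {\it table} we mean a bounded convex domain $\Omega\subset\R^2$ whose boundary is $C^\infty$ and has positive curvature. We identify it with its support function $h$, which is smooth, is $2\pi$-periodic and satisfies $h+h''>0$. The boundary is real-analytic if and only if $h$ is.

Let $(\psi,p)$ denote the line $\{x_1\cos\psi+x_2\sin\psi=p\}$, oriented by $e(\psi)=(-\sin\psi,\cos\psi)$. The billiard map $f$ sends a line $(\psi,p)$ meeting $\Omega$ to the reflected line $(\psi',p')$, where we choose $0<\psi'-\psi<2\pi$. We use the generating function of Bialy and Mironov \cite{BM17}:
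\begin{equation}\label{gen}
S_h(\psi,\psi')=2h(\tau)\sin\delta,\qquad \tau=\frac{\psi+\psi'}2,\quad \delta=\frac{\psi'-\psi}2 .
\end{equation}
It satisfies $p=-\partial_1S_h$, $p'=\partial_2S_h$ and $\partial_1\partial_2S_h=\frac12(h+h'')(\tau)\sin\delta>0$. So $f$ is an area-preserving twist map, and $\psi'$ is a decreasing function of $p$. Orbits are the stationary configurations of $\sum_j S_h(\psi_j,\psi_{j+1})$. Note that $S_h$ is linear in $h$.\\

\noindent{\bf 1.1 - Marked length spectrum and Mather's $\beta$-function.}

For a rational number $P/k\in(0,1)$, the quantity $-k\beta(P/k)$ is the maximal perimeter of an inscribed $k$-gon winding $P$ times. This defines a continuous convex function $\beta$ on $(0,1)$, which encodes the maximal marked length spectrum. We shall use the following classical facts \cite{Mather90,MF}.
\begin{itemize}
\item An essential ({\it i.e.}, non-contractible) invariant curve is a Lipschitz graph. The mean chord length of its orbits is $-\beta(\om)$, where $\om$ is its rotation number.
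\item $\beta$ is differentiable at every irrational number.
\item $\beta$ is differentiable at a rational number if and only if there is an essential invariant curve made of periodic points with that rotation number. We call it a {\it periodic curve}.\\
\end{itemize}

\noindent{\bf 1.2 - Integrable annuli and Birkhoff conjecture.}

For a non-empty open interval $J\subset(0,1)$, let $\I_J$ be the set of tables whose $\beta$-function is differentiable on $J$. Ellipses belong to $\I_{(0,1/2)}$. The strongest usual form of the conjecture of Birkhoff and Poritsky \cite{Por} asks for the converse, with no condition on $J$.\\

\noindent{\bf Question.} {\it Is every table in $\I_J$ an ellipse?}\\

Bialy \cite{Bialy} proved that only discs have a completely foliated phase space. Bialy and Mironov \cite{BM22} answered the question for centrally symmetric tables foliated from the boundary up to rotation number $1/4$. For tables close to ellipses, with caustics accumulating at the boundary, see \cite{ADK,KS,Koval}. Two recent preprints by OpenAI \cite{OAI1,OAI2} prove that a table is an ellipse if a full neighbourhood of the boundary is foliated. Their first step, which is the earlier result closest to ours, shows that periodic curves with rotation numbers $1/k$, for all large $k$, force the boundary to be analytic.

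All these results need integrability to reach the boundary. Huang \cite{Huang} has recently studied interior caustics for tables close to a non-circular ellipse. For a general table and a general interval $J$, we know of no earlier rigidity or regularity theorem.\\

\noindent{\bf 1.3 - Main results.}

\begin{Teo}\label{main}
If the $\beta$-function of a table $\Omega$ is differentiable on some non-empty open interval, then $\partial\Omega$ is real-analytic. This applies, in particular, if some open annulus of the phase space is foliated by essential invariant curves.
\end{Teo}

We assume neither symmetry nor closeness to an ellipse, and the foliation need only be continuous.

\begin{Cor}\label{cor}
{\rm(i)} If $\partial\Omega$ fails to be analytic at even one point, then no annulus is foliated by essential invariant curves, and $\beta$ has a dense set of corners.

{\rm(ii)} If $\Omega\in\I_J$ and $\partial\Omega$ contains an arc of an ellipse, then $\partial\Omega$ is that ellipse.
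\end{Cor}

The next result shows that the remaining analytic tables form a very small set.

\begin{Teo}\label{finite}
Every $h\in\I_J$ has a $C^{50}$-neighbourhood $\mathcal U$ and constants $C,M$ such that
$$
\|h_1-h_2\|_{C^0}\le C\max_{|l|\le M}|\hat h_1(l)-\hat h_2(l)|\qquad\text{for all } h_1,h_2\in\mathcal U\cap\I_J .
$$
Hence $\bigcup_J\I_J$ is a countable union of sets of finite Hausdorff dimension, with respect to the Hausdorff distance between tables.
\end{Teo}

Huang and Kaloshin \cite{HK} obtained a related finite-dimensionality result for deformations that are integrable near the boundary.

For discs we can also solve the inverse problem on an arbitrary interval. We say that $\Omega$ has a {\it smooth invariant curve} of rotation number $\om$ if there is a $C^3$ function $K$, with $K'>0$ and $K(\theta+1)=K(\theta)+2\pi$, such that $\psi_j=K(\theta+j\om)$ is an orbit for every $\theta$.

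\begin{Teo}\label{disc}
If $\Omega$ has a smooth invariant curve of irrational rotation number $\om$, then
$$
\limsup_{\nu\to0}\frac{\beta(\om+\nu)-2\beta(\om)+\beta(\om-\nu)}{\nu^2}+\pi^2\beta(\om)\le0,
$$
with equality if and only if $\Omega$ is a disc. Moreover, a table whose $\beta$-function agrees with that of a disc on some open interval is congruent to that disc.
\end{Teo}

The inequality $\beta_3+\pi^2\beta_1\le0$ between Taylor coefficients at $0$, found in \cite[Corollary 1]{Sor}, is the limiting case $\om\to0$. Our proof uses test configurations for \eqref{gen}, as do the inequalities of Baranzini, Bialy and Sorrentino \cite{BBS}. Those compare $\beta(\om)$ with the perimeter, which does not appear here.

\begin{Rem}
We do not answer the Question for analytic tables. Theorems \ref{main} and \ref{finite} reduce it to that case and, locally, to finitely many parameters.
\end{Rem}

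\begin{Rem}
Testing periodic curves against Fourier modes goes back to \cite{ADK}, and using these tests in a Newton scheme to gain analyticity is the strategy of \cite{OAI2}. Near the boundary the resulting linear system is close to the identity on high modes. In the interior it is not, since each test mixes neighbouring modes at order one. The new ingredient is the exact formula \eqref{poisson}, which turns the absence of conjugate points into invertibility of this system. The same principle is familiar for geodesic X-ray transforms \cite{SU}. No result of \cite{OAI1,OAI2} is used.
\end{Rem}

The article is organized as follows. Theorem \ref{main} is proved in subsections \ref{s1}--\ref{s5}. Corollary \ref{cor} and Theorem \ref{finite} are deduced in subsection \ref{s6}, and Theorem \ref{disc} is proved in subsection \ref{s7}. Section \ref{ex} contains examples.

\section{Proof of Theorem \ref{main}}

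We approximate $h\in\I_J$ by analytic tables, and improve the approximation without losing the strip of analyticity. The steps are:
\begin{itemize}
\item[\S\ref{s1} -] find a Diophantine invariant curve with rotation number $\om\in J$;
\item[\S\ref{s2} -] study analytic tables that have such a curve;
\item[\S\ref{s3} -] recover a function from certain oscillatory integrals, indexed by the fractions near $\om$;
\item[\S\ref{s4} -] show that periodic curves make these integrals small for the approximation error;
\item[\S\ref{s5} -] iterate.
\end{itemize}

\subsection{Periodic curves and a Diophantine curve}\label{s1}

We first recall why a foliated annulus gives $h\in\I_J$ for some $J$. The leaves are ordered graphs. By the twist condition, the lifts $F$ of the circle maps induced on them are strictly ordered, so the rotation number is continuous and monotone.

It is in fact strictly monotone. Strictly ordered lifts cannot share an irrational rotation number. If a whole sub-annulus had rotation number $P/k$, Poincar\'e recurrence would give $F^k=\mathrm{id}+2\pi P$ on all its leaves, contradicting the strict order.

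So the rotation numbers fill an interval. A leaf with rotation number $P/k$ is a limit of leaves on which $F^k>\mathrm{id}+2\pi P$, and also of leaves on which $F^k<\mathrm{id}+2\pi P$. It is therefore a periodic curve.

\begin{Lem}\label{const}
Let $h\in\I_J$ and $P/k\in J$, not necessarily in lowest terms. Every orbit segment $\psi_0,\dots,\psi_k$ with $\psi_k=\psi_0+2\pi P$ lies on the periodic curve of rotation number $P/k$. All these segments have the same action $\sum_{j<k}S_h(\psi_j,\psi_{j+1})$.
\end{Lem}

\begin{proof}
Let the curve be $p=u(\psi)$, with induced map $F$. An orbit starting below the curve stays below it. By the twist condition it satisfies $\psi_{j+1}>F(\psi_j)$, and so $\psi_k>F^k(\psi_0)=\psi_0+2\pi P$. For an orbit above the curve the inequalities are reversed. Along the curve, the derivative of the action with respect to $\psi_0$ is $p_k-p_0=0$.
\end{proof}

\begin{Lem}\label{curve}
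If $h\in\I_J$, then the table has a smooth invariant curve with $K\in C^{120}$, whose rotation number $\om\in J$ satisfies, for some $\gamma>0$,
\begin{equation}\label{dio}
|n\om-l|\ge\gamma n^{-2}\qquad(n\ge1,\ l\in\Z).
\end{equation}
\end{Lem}

\begin{proof}
Fix $P/k\in J$ and its periodic curve $\Gamma=\{p=u(\psi)\}$. The map $F$ is bi-Lipschitz. So the previous proof gives $\psi_k-F^k(\psi_0)\ge c\,(u(\psi_0)-p_0)$ just below $\Gamma$, with $c>0$. Thus $b:=-\partial\psi_k/\partial p_0>0$ on $\Gamma$, and $\Gamma$ is $C^\infty$ by the implicit function theorem.

Put $x=\int b^{-1/2}d\psi$ and $Y=b^{1/2}(u-p)$, and multiply both by a constant so that $x$ has period $1$. In these coordinates $f^k$ preserves area and reads
$$(x,Y)\mapsto\big(x+Y+O(Y^2),\ Y+O(Y^2)\big).$$
Computing the Jacobian shows that the last error is in fact $O(Y^3)$. With $Y=\e z$, $z\in[1,2]$, the map becomes $(x+\e(z+\Phi_1),\,z+\e\Phi_2)$, where $\Phi_i=O(\e)$ in every $C^l$ norm. It has the intersection property, because it preserves area and $\Gamma$.

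Moser's small twist theorem \cite[Theorem 3]{Moser} applies to such maps once $\Phi_1,\Phi_2$ are small in a suitable $C^l$ norm, independently of $\e$. It gives an invariant graph $\Gamma'$ of any prescribed finite class of smoothness. In a regular parametrization of that class, $f^k$ acts on $\Gamma'$ as a rotation by a number $\alpha$ with $|n\alpha-l|\ge c\e n^{-3/2}$.

The curves $\Gamma'$ and $f(\Gamma')$ enclose the same area with $\Gamma$, so they meet. Their intersection is closed and $f^k$-invariant, so they coincide. On $\Gamma'$ the map $f$ commutes with an irrational rotation. Hence it is a rotation by some $\om$ with $k\om\equiv\alpha$ modulo $1$. This gives \eqref{dio}, and $\om\in J$ for small $\e$.
\end{proof}

From now on this $\om$ is fixed.

\subsection{Analytic tables with an invariant curve}\label{s2}

Let $\A_\s=\{|\im\theta|<\s\}$. We write $\|\cdot\|_{j,U}$ for the supremum over $U$ of the derivatives of order at most $j$. We abbreviate it to $\|\cdot\|_{j,\s}$ if $U=\A_\s$, and to $\|\cdot\|_j$ if $U=\R$. For a function $\Phi$ of $\theta$, put $\Phi^\pm=\Phi(\cdot\pm\om)$. Given functions $g$ and $K$, set
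\begin{gather*}
\tau=\tfrac12(K+K^+),\qquad\delta=\tfrac12(K^+-K),\qquad q=\tfrac12(g+g'')(\tau)\,\sin\delta\;K'\,K'^+,\\
E(g,K)=\partial_2S_g(K^-,K)+\partial_1S_g(K,K^+).
\end{gather*}

\begin{Def}
The pair $(g,K)$ is {\it $B$-regular of width $\s$} if:
\begin{itemize}
\item $K-2\pi\theta$ is $1$-periodic and holomorphic on $\A_\s$, and $g$ is $2\pi$-periodic and holomorphic on $U=\tau(\A_\s)$;
\item both are real on $\R$, and $\|K-2\pi\theta\|_{50,\s}\le B$, $\|g\|_{50,U}\le B$;
\item on $\R$, the functions $K'$, $g+g''$, $\delta$ and $\pi-\delta$ are at least $1/B$.
\end{itemize}
It is {\it exact} if moreover $E(g,K)=0$.
\end{Def}

Until the end of subsection \ref{s6}, the positive constants $C$, $c$, $\s_*$, and those implicit in $O(\cdot)$, depend only on $B$, $\om$, $\gamma$ and $J$. {\it They never depend on $\s$.} We always assume $\s\le\s_*$, with $\s_*$ small.

The real parts of $K'$, $\tau'$, $\sin\delta$, $q$ and $1/q$ are then at least $c$ on $\A_\s$. In particular $\tau$ is injective, and
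\begin{equation}\label{discs}
U\text{ contains the disc of radius $cd$ about $\tau(\theta)$, for every }\theta\in\A_{\s-d}.
\end{equation}
By \eqref{dio} and Fourier series, if $\Phi$ has zero mean then $Z^+-Z=\Phi$ has a zero-mean solution, with
\begin{equation}\label{coh}
\|Z\|_{j-4,\s}\le C\|\Phi\|_{j,\s},\qquad\|Z\|_{0,\s-d}\le Cd^{-3}\|\Phi\|_{0,\s}.
\end{equation}

We shall use two identities from \cite{LM}. They hold for any value of $\om$, and $dE$ denotes the derivative with respect to $K$:
\begin{equation}\label{LM}
\int_0^1K'E\,d\theta=0,\qquad K'\,dE(K'y)=q\,(y^+-y)-q^-(y-y^-)+K'E'y .
\end{equation}
For the first, note that $K'E$ and $\frac d{d\theta}S_g(K,K^+)$ have the same mean. The second follows from $dE(K')=E'$.

For $\Phi$ of zero mean, the equation
\begin{equation}\label{second}
q\,(y^+-y)-q^-(y-y^-)=\Phi
\end{equation}
is solved by two applications of \eqref{coh}. First solve $Z-Z^-=\Phi$. Then solve $y^+-y=(Z+\mathrm{const})/q$, choosing the constant so that the right side has zero mean.

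The next lemma is the invariant curve theorem of \cite{LM}. We recall its proof because we need the dependence on $d$.

\begin{Lem}\label{kam}
Let $(g,K)$ be $B$-regular of width $\s$, let $0<d\le\s/2$, and suppose that $\|E(g,K)\|_{0,\s}\le\eta\le cd^{12}$. Then there is $\tilde K$, real on $\R$ and with $\tilde K-K$ periodic, such that
$$E(g,\tilde K)=0,\qquad\tilde\tau(\A_{\s-d})\subset U,\qquad\|\tilde K-K\|_{50,\s-d}\le Cd^{-56}\eta .$$
\end{Lem}

\begin{proof}
Solve \eqref{second} with $\Phi=-K'E$, and put $v=K'y$. On $\A_{\s-3d_1}$ we have $|v|\le Cd_1^{-6}\eta$ and $|v'|\le Cd_1^{-7}\eta$. By \eqref{LM}, on the same strip,
$$E(g,K+v)=E'y+O(|v|^2)=O(d_1^{-12}\eta^2).$$
Repeat this step with $d_n=2^{-n}d/10$. The errors converge quadratically, and the corrections add up to $O(d^{-6}\eta)$ on $\A_{\s-d/2}$. Throughout, $g$ is evaluated inside $U$ by \eqref{discs}, and the lower bounds on $K'$ and $q$ persist. Cauchy's estimate gives the last claim.
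\end{proof}

We now vary the rotation number. Let $(g,K)$ be exact and $B$-regular of width $\s$. Put $\kappa=(\int_0^1q^{-1}d\theta)^{-1}$, and define $y$, of zero mean, and $a$ by
\begin{equation}\label{defa}
1+y^+-y=\frac\kappa q,\qquad a=y+\mu\,\frac\kappa q,\qquad\text{where }\mu=\frac{K'^+}{K'+K'^+}.
\end{equation}
By \eqref{coh}, $\|a\|_{40,\s}\le C$.

\begin{Lem}\label{expand}
There are periodic functions $K_1,\dots,K_4$, real on $\R$ and with $\|K_i\|_{10,\s}\le C$, with the following property. For small real $\nu$, put $K_\nu=K+\nu K_1+\dots+\nu^4K_4$. Let $E_\nu$ and $\tau_\nu$ be formed from $(g,K_\nu)$, with $\om+\nu$ in place of $\om$. Then on $\A_{\s-C|\nu|}$
$$|E_\nu|+|E_\nu'|\le C|\nu|^5,\qquad\tau_\nu=\tau+\nu\,\tau'a+O(\nu^2).$$
Moreover, on $\R$,
\begin{equation}\label{noconj}
a^++1-a\ge c .
\end{equation}
\end{Lem}

\begin{proof}
With $K_1=K'y$, the coefficient of $\nu$ in $K'E_\nu$ is
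$$q\,(1+y^+-y)-q^-(1+y-y^-)=\kappa-\kappa=0 .$$
Suppose that $K_1,\dots,K_{i-1}$ give $E_\nu=\nu^i\Phi+O(\nu^{i+1})$. The first identity in \eqref{LM} shows that $K'\Phi$ has zero mean. By the second identity and \eqref{second}, we can choose $K_i$ with $dE(K_i)=-\Phi$. By the first estimate in \eqref{coh}, each step loses at most ten derivatives and does not shrink the strip. Taylor's formula in $\nu$, together with \eqref{discs}, gives the bound on $E_\nu$ and $E_\nu'$.

The coefficient of $\nu$ in $\tau_\nu$ is $\frac12\big(K'y+K'^+(y^++1)\big)=\tau'a$. Finally,
$$a^++1-a=(1-\mu)\frac\kappa q+\mu^+\frac\kappa{q^+},$$
and $c\le\mu\le1-c$ on $\R$.
\end{proof}

Inequality \eqref{noconj} says that the Jacobi field $j+a(\theta+j\om)$ is strictly increasing in $j$. This expresses the absence of conjugate points along the invariant curve.

\subsection{An inversion formula}\label{s3}

We keep an exact $B$-regular pair $(g,K)$ of width $\s$. For integers $k,P$ write $t=P-k\om$. For a $1$-periodic function $G\in C^2$ define
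$$
L_{k,P}G=\int_0^1G(x)\,e^{-2\pi ikx+2\pi i\,t\,a(x)}\,dx .
$$
A {\it weight of exponent $\s'$} is a bounded function $w:\Z\to[1,\infty)$ such that $w(k+l)\le w(k)e^{2\pi\s'|l|}$ for all $k,l$. We put $\|G\|_w=\sum_kw(k)|\hat G(k)|$.

\begin{Lem}\label{inv}
There is $T$, depending only on $B$, $\om$ and $\gamma$, such that for every weight of exponent $\s$
$$
\|G\|_w\le C\sum_{k\in\Z}w(k)\,\Lambda_k(G),\qquad\text{where }\ \Lambda_k(G)=\max_{|P-k\om|\le T}|L_{k,P}G| .
$$
\end{Lem}

\begin{proof}
Fix $\phi_0\in C_c^\infty(-1,1)$ with integral $1$. Put $\phi(t)=T^{-1}\phi_0(t/T)$ and
$$\chi(z)=\int\phi(t)e^{2\pi itz}dt=\chi_0(Tz).$$
Then $\chi(0)=1$, and $\chi_0$ is entire and rapidly decreasing, with its derivatives, on every horizontal strip. Poisson's formula gives
$$\sum_P\phi(P-k\om)\,e^{2\pi i(P-k\om)z}=\sum_me^{2\pi imk\om}\chi(z+m).$$
Take $z=a(x')-a(x)$, multiply by $G(x')e^{2\pi ik(x-x')}$, integrate in $x'$ and sum over $k$. By Fourier inversion,
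\begin{equation}\label{poisson}
\sum_{k,P}\phi(t)\,(L_{k,P}G)\,e^{2\pi ikx-2\pi i\,t\,a(x)}=G(x)+\sum_{m\ne0}\chi(A_m(x))\,G(x+m\om),
\end{equation}
where $A_m(x)=a(x+m\om)+m-a(x)$.

By \eqref{noconj}, $|A_m|\ge c|m|$ on $\R$. Also $\|A_m-m\|_{2,\s}\le C$. So on $\A_\s$ we have $|A_m|\ge c|m|/2$ and $|\im A_m|\le C\s$. If $\s T\le1$, it follows that
$$\sum_{m\ne0}\|\chi\circ A_m\|_{2,\s}\le C\sum_{m\neq0}T^2(T|m|)^{-4}\le CT^{-2},$$
with $C$ independent of $T$.

For periodic holomorphic $\Phi$ we have $\sum_le^{2\pi\s|l|}|\hat\Phi(l)|\le C\|\Phi\|_{2,\s}$, and therefore $\|\Phi G\|_w\le C\|\Phi\|_{2,\s}\|G\|_w$. Translations preserve $\|\cdot\|_w$. We fix $T$ so large that the last sum in \eqref{poisson} has norm at most $\frac12\|G\|_w$, and we require $\s_*\le1/T$. Since $\|e^{-2\pi ita}\|_{2,\s}\le C$ for $|t|\le T$, the left side of \eqref{poisson} has norm at most $C\sum_kw(k)\Lambda_k(G)$.
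\end{proof}

\subsection{The constraint given by a periodic curve}\label{s4}

In addition to $(g,K)$, let $h\in\I_J$ satisfy $\|h\|_{50}\le B$. On the real line, set
$$r=h-g,\qquad G=2\sin\delta\cdot(r\circ\tau).$$

\begin{Lem}\label{test}
Suppose that $|k|\ge C/\s$, $k^4\|r\|_2\le c$ and $|P-k\om|\le T$. Then
\begin{equation}\label{constraint}
L_{k,P}G=\int_0^1G(x)\,R_{k,P}(x)\,e^{-2\pi ikx}dx+O\big(e^{-2\pi\s|k|}\big)+O\big(k^4\|r\|_1^2\big),
\end{equation}
where $R_{k,P}$ is periodic, holomorphic and $O(1/|k|)$ on $\A_{\s-C/|k|}$. If $g\in\I_J$ as well, the exponential term can be omitted.
\end{Lem}

\begin{proof}
By complex conjugation we may assume $k>0$. Put $\nu=t/k$, so that $\om+\nu=P/k$. This number lies in $J$, because $k\ge C/\s_*$ is large.

\smallskip
{\it Step 1: a stationary configuration for $g$.} For $\theta\in\A_{\s-C/k}$, let $\psi^0_j=K_\nu(\theta+jP/k)$. We regard
$$W_g(\psi)=\sum_{j=0}^{k-1}S_g(\psi_j,\psi_{j+1})$$
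as a function of $\psi_1,\dots,\psi_{k-1}$, with the ends frozen at $\psi_0^0$ and $\psi_k^0=\psi^0_0+2\pi P$. We use the maximum norm on $\C^{k-1}$.

If $C$ is large, then by \eqref{discs} $W_g$ is defined on the ball of radius $1/k$ about $\psi^0$. Its tridiagonal Hessian has a bounded Lipschitz constant there. By Lemma \ref{expand}, its gradient at $\psi^0$ is $O(k^{-5})$.

Let $H$ be the Hessian at $\psi^0$. Put $u_j=K_\nu'(\theta+jP/k)$ and $q_j=u_ju_{j+1}\,\partial_1\partial_2S_g(\psi^0_j,\psi^0_{j+1})$. As in \eqref{LM}, for every sequence $(y_j)$ with $y_0=y_k=0$,
$$u_j\,\big(H(uy)\big)_j=q_j(y_{j+1}-y_j)-q_{j-1}(y_j-y_{j-1})+O(k^{-5})\,y_j .$$
Here $c\le|u_j|,|q_j|\le C$ and $\re(1/q_j)\ge c$.

Put $z_j=q_j(y_{j+1}-y_j)$, and suppose that $|z_j-z_{j-1}|\le1$ for all $j$. Then $|z_j-z_0|\le k$, and $\sum_jz_j/q_j=0$ forces $|z_0|\le Ck$. Hence $|y_j|\le Ck^2$. Absorbing the $O(k^{-5})$ term, we get $\|H^{-1}\|\le Ck^2$.

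So $v\mapsto v-H^{-1}\nabla W_g(\psi^0+v)$ is a contraction of a ball of radius $Ck^{-3}$. It gives a stationary configuration
$$\psi^g_j(\theta)=\psi^0_j(\theta)+O(k^{-3}),$$
which is holomorphic in $\theta$, real for real $\theta$, and satisfies $\psi_j^g(\theta+1)=\psi_j^g(\theta)+2\pi$.

\smallskip
{\it Step 2: comparison with $h$.} Let $\theta$ be real. We have $W_h=W_g+W_r$. At $\psi^g$ the gradient of $W_h$ is $O(\|r\|_1)$, and its Hessian is $H+O(k^{-3}+\|r\|_2)$. Since $k^4\|r\|_2\le c$, the same contraction argument gives a stationary configuration $\psi^h=\psi^g+O(k^2\|r\|_1)$ of $W_h$, with the same ends.

Its increments lie in $(0,2\pi)$, so it is an orbit segment for $h$. By Lemma \ref{const}, $W_h(\psi^h)$ does not depend on $\theta$. As $\psi^g$ is stationary for $W_g$, Taylor's formula gives
$$\mathrm{const}=W_g(\psi^g(\theta))+W_r(\psi^g(\theta))+O(k^5\|r\|_1^2).$$

The first term on the right is periodic, holomorphic and $O(k)$ on $\A_{\s-C/k}$. So its $k$-th Fourier coefficient is $O(ke^{-2\pi\s k})$. If $g\in\I_J$, this term is constant by Lemma \ref{const}. Therefore
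\begin{equation}\label{avg}
\frac1k\sum_{j=0}^{k-1}\int_0^1S_r(\psi^g_j,\psi^g_{j+1})\,e^{-2\pi ik\theta}d\theta=O(e^{-2\pi\s k})+O(k^4\|r\|_1^2),
\end{equation}
with no exponential term if $g\in\I_J$.

\smallskip
{\it Step 3: change of variable.} In the $j$-th integral replace $\theta$ by $\theta-jP/k$. This does not change $e^{-2\pi ik\theta}$. The argument of $r$ becomes $\tau_\nu(\theta)+O(k^{-3})$. By Lemma \ref{expand} it equals $\tau(x)$, where
$$x=\theta+\nu a(\theta)+O(k^{-2}).$$
After enlarging $C$, Cauchy's estimate shows that this relation can be inverted holomorphically for $x\in\A_{\s-C/k}$, with
$$\theta=x-\nu a(x)+O(k^{-2}),\qquad\frac{d\theta}{dx}=1+O(1/k).$$
The sine factor in $S_r$ equals $\sin\delta(x)\,(1+O(1/k))$. Since $k\nu=t$, the $j$-th integral is
$$\int_0^1G(x)\,e^{-2\pi ikx+2\pi i\,t\,a(x)}\,\big(1+O(1/k)\big)\,dx .$$
Here the term $O(1/k)$ is periodic and holomorphic on $\A_{\s-C/k}$, with a bound uniform in $j$. Inserting this in \eqref{avg} gives \eqref{constraint}.
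\end{proof}

We can now combine the last two lemmas.

\begin{Lem}\label{key}
Suppose that $\|r\|_0\le\e\le c$, $0<d\le\s$ and $N\ge C/d$. Then for every weight $w$ of exponent $\s-d$,
\begin{equation}\label{keyeq}
\|G\|_w\le C\sum_{|k|\le N}w(k)\Lambda_k(G)+C\sum_{|k|>N}w(k)e^{-2\pi\s|k|}+C\e^{5/3}\sup w .
\end{equation}
If $g\in\I_J$, the second sum can be omitted.
\end{Lem}

\begin{proof}
We estimate the terms with $|k|>N$ in Lemma \ref{inv}. Put $N'=\e^{-1/20}$.

The functions $Ge^{2\pi ita}$ are bounded in $C^{40}$, so $\Lambda_k(G)\le C|k|^{-40}$. The terms with $|k|>N'$ therefore contribute at most $C\e^{39/20}\sup w$.

Since $\|r\|_{50}\le2B$, interpolation gives $\|r\|_1\le C\e^{49/50}$ and $\|r\|_2\le C\e^{24/25}$. So Lemma \ref{test} applies for $N<|k|\le N'$. The last terms in \eqref{constraint} contribute at most $CN'^5\e^{49/25}\sup w\le C\e^{5/3}\sup w$. The exponential terms give the second sum in \eqref{keyeq}.

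Finally, as $N\ge C/d$, we have $|\hat R_{k,P}(l)|\le CN^{-1}e^{-2\pi(\s-d/2)|l|}$ for these $k$. So the integrals in \eqref{constraint} contribute at most
$$\frac CN\sum_{k,l}w(k-l)\,|\hat G(k-l)|\,e^{-\pi d|l|}\le\frac C{Nd}\,\|G\|_w .$$
The norm $\|G\|_w$ is finite, so for $Nd$ large this term can be absorbed in the left side.
\end{proof}

\subsection{The iteration and end of the proof of Theorem \ref{main}}\label{s5}

\begin{Prop}\label{step}
Let $(g,K)$ be exact and $B$-regular of width $\s$. Let $h\in\I_J$ satisfy $\|h\|_{50}\le B$ and $\|h-g\|_0\le\e$. Let $0<\lambda\le1/10$ and $d=\lambda\s$, and suppose that $\e^{\lambda/2}\le cd^{60}$. Then there is an exact pair $(\tilde g,\tilde K)$ of width $\s-3d$, whose domain $\tilde U$ is contained in $U$, such that
$$\|h-\tilde g\|_0\le\e^{4/3},\qquad\|\tilde g-g\|_{50,\tilde U}+\|\tilde K-K\|_{50,\s-3d}\le Cd^{-60}\e^{\lambda/2}.$$
\end{Prop}

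\begin{proof}
Apply Lemma \ref{key} with
$$w(k)=\min\big(e^{2\pi(\s-d)|k|},\ \e^{-4/3}\big),\qquad N=\frac{\log(1/\e)}{2\pi\s}.$$
This is allowed, since $Nd=\frac1\pi\log(\e^{-\lambda/2})$ is large when $c$ is small.

For $|k|\le N$ we have $\Lambda_k(G)\le C\e$ and $w(k)\le\e^{\lambda-1}$. So the three terms in \eqref{keyeq} are at most $CN\e^\lambda$, $Cd^{-1}\e^\lambda$ and $C\e^{1/3}$. Since $Nd\,\e^{\lambda/2}\le1$, we obtain
$$\|G\|_w\le Cd^{-1}\e^{\lambda/2}.$$

Write $G=G^\flat+G^\sharp$, where $G^\flat$ consists of the Fourier modes with $w(k)<\e^{-4/3}$. Then
$$\|G^\flat\|_{0,\s-d}\le\|G\|_w,\qquad\|G^\sharp\|_0\le\e^{4/3}\|G\|_w .$$
On $\tau(\A_{\s-d})$, define
$$\tilde g=g+\Big(\frac{G^\flat}{2\sin\delta}\Big)\circ\tau^{-1}.$$
This function is $2\pi$-periodic and real on $\R$, and $\|h-\tilde g\|_0\le C\|G^\sharp\|_0\le\e^{4/3}$.

By \eqref{discs} and Cauchy's estimate, the $j$-th derivative of $\tilde g-g$ is $O(d^{-j-1}\e^{\lambda/2})$ on $\tau(\A_{\s-2d})$. So $(\tilde g,K)$ is $2B$-regular of width $\s-2d$, and $\|E(\tilde g,K)\|_{0,\s-2d}\le Cd^{-2}\e^{\lambda/2}$. Lemma \ref{kam}, used with $2B$ in place of $B$, now provides $\tilde K$.
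\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h\in\I_J$, and let $K_*\in C^{120}$ be given by Lemma \ref{curve}, so that $E(h,K_*)=0$.

For small $\s_0$, truncate the Fourier series of $h$ and of $K_*-2\pi\theta$ at degree $1/\s_0$. Call the resulting pair $(g^{(0)},K^\circ)$. On strips of width $O(\s_0)$ the retained exponentials are bounded. So there is $B$, independent of $\s_0$, such that this pair is $(B/4)$-regular of width $4\s_0$ and $\|h\|_{50}\le B/4$.

The function $E(g^{(0)},K^\circ)$ is bounded on $\A_{4\s_0}$ and is $O(\s_0^{118})$ on $\R$. By the three lines theorem it is $O(\s_0^{59})$ on $\A_{2\s_0}$. For small $\s_0$, Lemma \ref{kam} with $d=\s_0$ gives an exact $(B/2)$-regular pair $(g^{(0)},K^{(0)})$ of width $\s_0$. Since $h$ is $C^\infty$, we may also assume that
$$\|h-g^{(0)}\|_0\le\tfrac12\e_0,\qquad\text{where }\e_0=\s_0^{12200}.$$

Now put
$$\lambda_n=\tfrac1{100}\big(\tfrac56\big)^n,\qquad\s_{n+1}=(1-3\lambda_n)\s_n,\qquad d_n=\lambda_n\s_n,\qquad\e_n=\e_0^{(4/3)^n}.$$
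Then $\s_n\ge\s_0/2$ and $\e_n^{\lambda_n/2}=\s_0^{61(10/9)^n}$. Hence
$$\sum_{n\ge0}d_n^{-60}\e_n^{\lambda_n/2}\le C\sum_{n\ge0}\big(\tfrac65\big)^{60n}\s_0^{(10/9)^n},$$
and the right side tends to $0$ with $\s_0$.

Fix $\s_0$ small. By induction, Proposition \ref{step} applies at every stage. It gives exact pairs $(g^{(n)},K^{(n)})$ of width $\s_n$ with $\|h-g^{(n)}\|_0\le\e_n$. These pairs remain $B$-regular, because the total increment is small.

By \eqref{discs}, all the $g^{(n)}$ are holomorphic on one strip $\{|\im\psi|<c\s_0\}$, and they converge uniformly there. Their limit equals $h$ on $\R$. So $h$ is real-analytic.
\end{proof}

\subsection{Proof of Corollary \ref{cor} and Theorem \ref{finite}}\label{s6}

Part (i) of Corollary \ref{cor} is the contrapositive of Theorem \ref{main}. For part (ii), note that two analytic support functions that agree on an interval are equal.

We turn to Theorem \ref{finite}. Keep $\om$, $B$, $\s_0$ and $(g^{(0)},K^{(0)})$ as above. If $h_1\in\I_J$ is close enough to $h$ in $C^{50}$, then $\|h_1\|_{50}\le B$ and $\|h_1-g^{(0)}\|_0\le\e_0$. So the same iteration applies to $h_1$. In the limit it gives an exact $B$-regular pair $(h_1,K)$, of a width $\s=c\s_0$ that does not depend on $h_1$.

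Let $h_2\in\I_J$ be a second table near $h$, and put $r=h_2-h_1$ and $\e=\|r\|_0$. Apply Lemma \ref{key} with $g=h_1$, $w\equiv1$, $d=\s$ and a fixed $N\ge C/\s$. Since $h_1\in\I_J$, we get
$$\e\le C\|G\|_w\le C\sum_{|k|\le N}\Lambda_k(G)+C\e^{5/3}.$$
Each of the finitely many numbers $L_{k,P}G$ occurring here has the form $\int_0^{2\pi}r\,\Phi\,d\psi$, where $\|\Phi\|_2\le C_N$ uniformly in $h_1$. Truncating the Fourier series of $\Phi$ at degree $M$ gives
$$|L_{k,P}G|\le C_N\max_{|l|\le M}|\hat r(l)|+C_N\,\e/M .$$
We take $M$ large and the neighbourhood small, and absorb the terms $\e/M$ and $\e^{5/3}$. This proves the estimate.

The Hausdorff distance between two tables is the $C^0$ distance between their support functions. So $\mathcal U\cap\I_J$ has a bi-Lipschitz embedding in $\R^{2M+1}$. Countably many such neighbourhoods cover $\I_J$, and it suffices to consider intervals $J$ with rational endpoints. \qed

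\subsection{Proof of Theorem \ref{disc}}\label{s7}

Let $X(\tau)$ be the boundary point whose outer normal has angle $\tau$. Then $S_h(\psi,\psi')=\langle X(\tau),e(\psi)-e(\psi')\rangle$. For a periodic configuration with increments in $(0,2\pi)$, summation by parts gives
$$\sum_jS_h(\psi_j,\psi_{j+1})=\sum_j\langle X(\tau_j)-X(\tau_{j-1}),e(\psi_j)\rangle .$$
This is at most the perimeter of the inscribed polygon with vertices $X(\tau_j)$. Consequently
\begin{equation}\label{var}
\int_0^1S_h\big(\tilde K(\theta),\tilde K(\theta+\om')\big)\,d\theta\le-\beta(\om')
\end{equation}
for every continuous $\tilde K$ with $\tilde K(\theta+1)=\tilde K(\theta)+2\pi$ whose increments $\tilde K(\theta+\om')-\tilde K(\theta)$ lie in $(0,2\pi)$. We have just shown this for rational $\om'$, and the general case follows by continuity.

Along an orbit, the action equals the length up to bounded boundary terms. So equality holds in \eqref{var} for the given invariant curve $(K,\om)$. Define $\tau$, $\delta$, $q$ and $\kappa$ as before, with $g=h$.

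\smallskip
{\it An upper bound for the second difference.} Let $\mathcal S(\theta,\theta')=S_h(K(\theta),K(\theta'))$. Choose a periodic function $V$ and a constant $b$ such that $\partial_1\mathcal S(\theta,\theta+\om)=-V'(\theta)-b$. Since $E(h,K)=0$, the function
$$\mathcal S(\theta,\theta')-V(\theta')+V(\theta)-b\,(\theta'-\theta)$$
has zero gradient on the line $\theta'=\theta+\om$, and its mixed derivative there is $q$. So it equals $\mathrm{const}-\frac12q(\theta)u^2+O(u^3)$, where $u=\theta'-\theta-\om$.

Let $y$ be a real trigonometric polynomial. Taking $\tilde K=K\circ(\mathrm{id}+\nu y)$ and $\om'=\om+\nu$ in \eqref{var}, we get
$$\beta(\om+\nu)\le\beta(\om)-b\nu+\frac{\nu^2}2\int_0^1q\,(1+y^+-y)^2d\theta+O(\nu^3).$$
Since $\om$ is irrational, $1+y^+-y$ can be made uniformly close to $\kappa/q$. So the upper limit in Theorem \ref{disc} is at most $\kappa$.

\smallskip
{\it An upper bound for $\kappa$.} Write $\rho=(h+h'')\circ\tau$. Then $\int(K'K'^+)^{1/2}\le2\pi$, and the Cauchy--Schwarz inequality gives
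$$\frac1{4\pi^2}\le\Big(\int_0^1(K'K'^+)^{-1/2}d\theta\Big)^2\le\int_0^1\frac{d\theta}q\cdot\int_0^1\frac12\rho\sin\delta\,d\theta .$$
By \eqref{var} with $\tilde K=K+\mathrm{const}$, the function $s\mapsto\int h(\tau+s)\sin\delta$ has a maximum at $s=0$. Hence $\int h''(\tau)\sin\delta\le0$, and
$$\kappa\le2\pi^2\int_0^1\rho\sin\delta\,d\theta\le2\pi^2\int_0^1h(\tau)\sin\delta\,d\theta=-\pi^2\beta(\om).$$
This proves the inequality.

If equality holds, then $\int(K'K'^+)^{1/2}=2\pi$, so $K'=K'^+$. Since $\om$ is irrational, $K'$ and $\delta$ are constant. Equality in the second Cauchy--Schwarz inequality then forces $\rho$ to be constant, so $\Omega$ is a disc. Conversely, the disc of radius $R$ has $\beta(\om)=-2R\sin\pi\om$, which gives equality.

Finally, suppose that $\beta(\om)=-2R\sin\pi\om$ on an interval $J$. Then $\Omega\in\I_J$, and Lemma \ref{curve} gives a smooth invariant curve with irrational rotation number in $J$. Equality holds there, so $\Omega$ is a disc, and its radius must be $R$. \qed

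\section{Some examples}\label{ex}

\subsection{The disc}
For $h\equiv R$ we have $K=2\pi\theta$, $\delta=\pi\om$, $q=\kappa=2\pi^2R\sin\pi\om$ and $a\equiv\frac12$. So $L_{k,P}G=e^{\pi it}\hat G(k)$, and each periodic curve tests a single Fourier mode, as in \cite{ADK}. If $J$ is short, there are low frequencies $k$ for which $J$ contains no fraction $P/k$. These modes are not tested at all, which explains the finitely many free coefficients in Theorem \ref{finite}.

\subsection{Ellipses}
Ellipses form a five-parameter family in $\I_J$ for every $J\subset(0,1/2)$. So $M\ge2$ in Theorem \ref{finite} whenever $h$ is an ellipse. By Theorem \ref{disc}, a non-circular ellipse satisfies $\beta''+\pi^2\beta<0$ at every irrational point of $(0,1/2)$.

\subsection{Tables with caustics that are not analytic}
The interval in Theorem \ref{main} cannot be replaced by a single rational number. Take $h=1+\e b$ with $\e$ small, where $b$ is smooth, is not analytic and satisfies $b(\psi+\pi)=-b(\psi)$. This table has constant width, so it has a periodic curve of rotation number $1/2$.

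Nor can the foliated annulus be replaced by a family of invariant curves of positive measure, since every table has such a family by Lazutkin's theorem \cite{Laz}. Corollary \ref{cor} shows that, for a non-analytic table, no such family can fill an open set.

\end{document}
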